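\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Nonlinear screening, L\'evy's Brownian motion, and the Shklovskii--Efros laws for compensated semiconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the classical model of a compensated semiconductor: donors and acceptors at Poisson locations in three dimensions interact by Coulomb's law, and an impurity can be neutralized at an energy cost $\Delta$. Shklovskii and Efros predicted in 1971--72 that, for large $\Delta$, the neutral impurities have density of order $\Delta^{-3}$ and screen charge fluctuations beyond a length of order $\Delta^{2}$. We prove both laws for the microscopic model, and show that neither has a logarithmic correction. We also identify the coefficient in the density law, which the heuristic theory leaves undetermined, as the value of a convex variational problem for L\'evy's Brownian motion on $\R^3$. For impurities of positive radius this is an obstacle problem. For point charges, close pairs of impurities survive in the limit as an inverse-square barrier. The results hold for ground states and for Gibbs states at temperatures $o(\Delta/\log\Delta)$; when the radius is positive they also hold for all metastable states.
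\end{abstract}

\textbf{AMS MSC codes:} primary 82B44; secondary 60G60, 60K35, 82D37, 49J45

\section{Introduction}

\subsection{Background and context}

A semiconductor is compensated when it contains nearly equal numbers of donors and acceptors. Almost all of them are then charged, and very few electrons are available to screen them. In units where the impurities have density one, a region of size $r$ has a net charge of order $r^{3/2}$, which creates a potential of order $r^{1/2}$. This diverges with $r$, so screening must occur however scarce the electrons are.

Shklovskii and Efros developed their theory of \emph{nonlinear screening} from this observation: see \cite{SE71}, \cite{SE72}, and Chapters 3 and 13 of their book \cite{SEbook}. If neutralizing an impurity costs an energy $\Delta$, the potential should grow freely until $r^{1/2}\approx\Delta$. The screening length should thus be of order $\Delta^2$, and the density of neutral impurities of order $r^{3/2}/r^3=\Delta^{-3}$. Read backwards, the last relation is their $(1-K)^{-1/3}$ law for the Fermi level, where $K$ is the ratio of acceptors to donors. They noted a second mechanism as well: two donors at distance less than $1/\Delta$ bind an electron, and such pairs also have density of order $\Delta^{-3}$. The argument does not say how the two mechanisms combine, and gives no numerical coefficient.

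The theory returned to prominence when Skinner, Chen and Shklovskii \cite{SCS} used it to explain the low bulk resistivity of topological insulators. Its exponents have since been questioned. B\"omerich, Lux, Feng and Rosch \cite{BLFR} simulated a model with a short-distance cutoff and found that the length governing the formation of electron puddles grows about linearly in $\Delta$ over the accessible range. They proposed the asymptotic form $\Delta^2/\log\Delta$.

We know of no proof of either law, even to order of magnitude. The closest rigorous work known to us on Coulomb systems with random nuclei, by Blanc and Lewin \cite{BL} and by Canc\`es, Lahbabi and Lewin \cite{CLL}, concerns the existence of thermodynamic limits and of mean-field ground states. Here we prove both laws for the discrete model itself, with no mean-field approximation, and we identify the coefficient.

The limit problem asks for the least Dirichlet energy of a function which follows L\'evy's Brownian motion within a given tolerance. Its one-dimensional analogue, the taut string accompanying a Wiener process, was studied by Lifshits and Setterqvist \cite{LS}. We borrow two standard techniques: the smearing of point charges, which goes back to Onsager (see \cite{LN}), and the comparison of a random variational problem with problems on large cubes, as in Dal Maso and Modica \cite{DM}. The specific point in our argument is that a single smearing radius separates the two mechanisms of Shklovskii and Efros. Above that radius the potential becomes Gaussian, and below it only isolated pairs matter.

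\subsection{Summary of results}

Let $(x_i)$ be a Poisson process of intensity one on the torus $(\R/L\mathbf Z)^3$. Let $\xi_i=\pm1$ be independent fair signs, with $+1$ for donors and $-1$ for acceptors. Write $\nabla^2$ for the Laplacian, and let $G$ be the periodic Coulomb kernel:
\[
-\nabla^2G=4\pi(\delta_0-L^{-3}),\qquad \int G=0 .
\]
Let $G^b$ be $G$ convolved twice with the uniform probability measure on a ball of radius $b$, with $G^0=G$. The radius $b\ge0$ of the impurities is fixed throughout.

We also fix the set $\Sigma$ of signs which may be neutralized: either $\Sigma=\{+1\}$ (\emph{one band}) or $\Sigma=\{+1,-1\}$ (\emph{two bands}). A \emph{state} is a family $s_i\in\{0,1\}$ with $s_i=0$ when $\xi_i\notin\Sigma$. Its charges are $q_i=\xi_i(1-s_i)$, it has $|s|=\sum s_i$ neutral impurities, and its energy is
\[
H(s)=\sum_{i<j}q_iq_jG^b(x_i-x_j)+\Delta|s| .
\]
The energy gained by screening is $\Gamma=H(0)-\min H$. With two bands this is a completely compensated semiconductor with gap $2\Delta$. With one band, $\Delta$ is the depth of the Fermi level below the donor level, and the uniform background contained in $G$ represents the small excess of donors. All limits for this model are taken along arbitrary sequences such that
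\begin{equation}\label{regime}
\Delta\to\infty,\qquad L/\Delta^2\to\infty .
\end{equation}
This includes taking the thermodynamic limit first.

To measure screening, fix $f\in C_c^\infty(\R^3)$ and consider the charge seen at scale $r$ near a point $y$, background included:
\[
Y_s(y)=\sum_iq_i\Big[f\Big(\frac{x_i-y}{r}\Big)-\frac{r^3}{L^3}\int f\Big].
\]
For $1\ll r\ll L$, the unscreened charge $Y_0$ is approximately normal with variance $r^3\int f^2$. We write $\langle\cdot\rangle$ for the expectation of the average over $y$.

The limit problem is as follows. Let $W$ be a white noise on $\R^3$, and let
\[
B(x)=\int\Big(\frac1{|x-y|}-\frac1{|y|}\Big)W(dy)
\]
be its Coulomb potential. This is L\'evy's Brownian motion, with $\E(B(x)-B(y))^2=4\pi|x-y|$. Put $U(t)=\sum_{\xi\in\Sigma}U_0(\xi t)$, where
\[
U_0(t)=\begin{cases}\dfrac{\pi}{12(1-t)^2}&\text{if }b=0\text{ and }t<1,\\[2mm] 0&\text{if }b>0\text{ and }t\le1,\\ +\infty&\text{otherwise.}\end{cases}
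\]
On the cube $Q_M=(0,M)^3$ define
\begin{gather*}
J(w)=\int_{Q_M}\Big(\frac{|\nabla w|^2}{8\pi}+U(B-w)\Big),\\
F(M)=\inf\Big\{J(w):\ w\in H^1(Q_M),\ \int_{Q_M}(B-w)=0\Big\}.
\end{gather*}

\begin{theorem}\label{main}
The limit $\gamma=\lim_{M\to\infty}M^{-3}\E F(M)$ exists and is finite. In the regime (\ref{regime}) the following statements hold.
\begin{enumerate}
\item $\E\Gamma\sim\gamma L^3\Delta^{-2}$.
\item $\gamma\ge U(0)+1/(32\pi)$. For point charges and two bands, $\gamma\ge7\pi/6=7U(0)$.
\item If $s$ is a ground state, then $\E|s|\sim2\gamma L^3\Delta^{-3}$.
\item If $s$ is a ground state, there is a constant $C=C(f,b)$ such that, for large $\Delta$ and $\Delta\le r\le\Delta^2$,
\[
r^{-3/2}\langle|Y_s-Y_0|\rangle\le C\,(r/\Delta^2)^{1/2},
\]
while for $r=t\Delta^2$ with $t\ge1$ fixed,
\[
\limsup\ r^{-3/2}\langle|Y_s|\rangle\le C\,t^{-1/2}.
\]
\item Points 3 and 4 also hold when $s$ is drawn from the Gibbs measure at a temperature $T=o(\Delta/\log\Delta)$. If $b>0$, they hold for any state whose energy cannot be lowered by changing a single $s_i$.
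\end{enumerate}
\end{theorem}

\begin{remark}
The existence of $\gamma$ and Point 1 are Corollary \ref{energy}. Point 2 is Proposition \ref{gamma}. Points 3 and 4 are contained in Theorem \ref{states}, and Point 5 then follows from Theorem \ref{robust}.
\end{remark}

Point 4 says that there is no screening at scales $\Delta\le r\ll\Delta^2$, in particular none at $r=\Delta^2/\log\Delta$, and that screening is nearly complete at large multiples of $\Delta^2$.

To read Point 3 as a law for the Fermi level, take one band, donor density $N_D$, electron density $(1-K)N_D$ and dielectric constant $\kappa$. Restoring units gives
\[
\Delta\sim2\gamma^{1/3}\,\frac{e^2N_D^{1/3}}{\kappa}\,(1-K)^{-1/3}.
\]
For point charges, counting close pairs alone amounts to replacing $\gamma$ by $U(0)=\pi/12$, and gives the coefficient $(2\pi/3)^{1/3}$. By Point 2 the true coefficient is strictly larger. For $b>0$ the constant $\gamma$ does not depend on $b$.

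Section \ref{PRE} fixes the scaling and recalls standard facts. Section \ref{TOOLS} states five lemmas, which are proved in the Appendix. Section \ref{MAIN} determines the energy. Section \ref{APP} deduces the density and the screening length, and ends with some open questions.

\section{Preliminaries: scaling and Coulomb energy}\label{PRE}

Put $\eta=\Delta^{-3}$ and $\ell=L/\Delta^2$. Divide lengths by $\Delta^2$ and energies by $\Delta^4$. The torus now has side $\ell$, the impurities have intensity $\eta^{-2}$, and
\[
H(s)=\eta^2\sum_{i<j}q_iq_jG^{b\eta^{2/3}}(x_i-x_j)+\eta|s|,
\]
where $G$ is the kernel of the new torus. We use these units except in Section \ref{ROB}. The regime (\ref{regime}) becomes $\eta\to0$, $\ell\to\infty$, and Point 1 of Theorem \ref{main} becomes $\E\Gamma\sim\gamma\ell^3$.

By scaling from the unit torus, $|G(x)|\le C/|x|$ and $|\nabla G(x)|\le C/|x|^2$, and $G(x)\to1/|x|$ as $\ell\to\infty$. The energy of a bounded charge density $\mu$ is
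\[
\cE(\mu)=\iint G(x-y)\,d\mu(x)d\mu(y)=\frac1{4\pi}\int|\nabla G*\mu|^2 .
\]
This is a non-negative quadratic form, and it vanishes on constant densities.

We smear charges over the radius
\[
a=\eta^{9/10}\ \text{ if }b=0,\qquad a=b\eta^{2/3}\ \text{ if }b>0 .
\]
In both cases $a\to0$, and $a\ge\eta^{9/10}$ for small $\eta$. Let $\sigma_i$ be the uniform probability measure on the ball of radius $a$ about $x_i$. Set
\[
V=\eta\sum_i\xi_i\,G*\sigma_i,\qquad \mu_s=\eta\sum_i\xi_is_i\sigma_i,\qquad w_s=G*\mu_s,
\]
\[
A(s)=\int V\,d\mu_s-\tfrac12\cE(\mu_s).
\]
Thus $V$ is the unscreened potential and $V-w_s$ is the potential in the state $s$. Both have spatial mean zero.

We use three standard probabilistic facts; see \cite{LP} for the first two and \cite[Chapter 5]{Bog} for the third.
\begin{enumerate}
\item (Mecke's formula.) The expectation of a sum over distinct points of a Poisson process is obtained by adding those points to the process and integrating them against the intensity.
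\item For bounded $k$, the variable $X=\eta\sum\xi_ik(x_i)$ has vanishing odd cumulants, and its cumulant of even order $j$ is $\eta^{j-2}\int k^j$. Hence for even $p$,
\begin{equation}\label{mom}
\E X^p\le C_p\max(\|k\|_2,\eta\|k\|_\infty)^p .
\end{equation}
\item (Gaussian Poincar\'e inequality.) If a functional of $W$ changes by at most $c\|h\|_2$ whenever $h\in L^2(\R^3)$ is added to $W$, then its variance is at most $c^2$.
\end{enumerate}

\section{Tools: smeared charges and the limit problem}\label{TOOLS}

\subsection{Microscopic tools}

We single out certain impurities, called \emph{carriers}. Each has a label $z_i>0$ and a binding energy $u_i=u(z_i)$.

\begin{definition}
If $b>0$, every impurity is a carrier, the labels are independent and uniform on $(0,1/(2\eta))$, and $u\equiv0$.

If $b=0$, call two impurities neighbors when their distance is less than $2a$. A \emph{doublet} consists of two neighbors of equal sign which have no other neighbors. In each doublet one member, chosen by a fair coin, is a carrier. If the two members are at distance $d$, its label is $z=\frac\pi6(d/\eta)^3$, and $u(z)=(\pi/6z)^{1/3}=\eta/d$.

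A carrier is \emph{active} if its sign belongs to $\Sigma$.
\end{definition}

There are no doublets when $b>0$. In both cases an elementary integration gives
\begin{equation}\label{Urep}
U(t)=\sum_{\xi\in\Sigma}\int_0^\infty\big(u(z)+\xi t-1\big)_+\,dz .
\end{equation}

\begin{lemma}\label{smear}
There are numbers $\eps\to0$, with $\eps\ge\eta G^a(0)$, and random variables $Z\ge0$, with $\E Z=o(\ell^3)$, such that every state satisfies
\begin{equation}\label{smearup}
H(0)-H(s)\le A(s)-(1-\eps)\eta|s|+\eta\sum_{\{i,j\}}u_i\max(s_i,s_j)+Z .
\end{equation}
The sum is over doublets, with $i$ denoting the carrier. Every state supported on active carriers satisfies
\begin{equation}\label{smearlow}
H(0)-H(s)\ge A(s)+\eta\sum_is_i(u_i-1-\eps)-Z .
\end{equation}
\end{lemma}

\begin{lemma}\label{pot}
The field $V-V(0)$ converges in law to $B$, uniformly on compact sets, and its supremum on a fixed compact set has bounded moments of all orders. There is a random smooth function $w_0$ on the torus such that $|V-w_0|\le1/8$, and such that the $C^1$ norm of $\nabla w_0$ on any unit ball has fourth moment at most $C$. Such a function also exists on $\R^3$ with $B$ in place of $V$.
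\end{lemma}

\begin{lemma}\label{carr}
Fix a cube $Q'\subset\R^3$, a sign $\xi$ and a bounded interval $I\subset(0,\infty)$. In the sums below, $i$ ranges over the carriers with $x_i\in Q'$, $\xi_i=\xi$ and $z_i\in I$.
\begin{enumerate}
\item The measure $\nu_{Q',\xi,I}=\eta\sum\sigma_i$ converges in probability to $|I|\mathbf 1_{Q'}dx$, both weakly and in $H^{-1}(\R^3)$.
\item The variable $\eta\sum u_i$ has mean at most $|Q'|\int_Iu$, and is bounded in $L^2$.
\end{enumerate}
\end{lemma}

\subsection{Tools for the limit problem}

Let $\Lambda=(0,\infty)$ for one band and $\Lambda=\R$ for two bands. The constraint in $F(M)$ can be traded for a multiplier. Put
\[
F_\lambda(M)=\inf_{w\in H^1(Q_M)}\Big(J(w)-\lambda\int_{Q_M}(B-w)\Big).
\]
The next lemma says that the multiplier may be chosen non-random. It rests on Gaussian concentration.

\begin{lemma}\label{dual}
We have $\E F(M)\le CM^3$ for $M\ge1$, and, as $M\to\infty$,
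\[
\E F(M)\le\sup_{\lambda\in\Lambda}\E F_\lambda(M)+o(M^3).
\]
\end{lemma}

Boundary values can also be prescribed at a negligible cost.

\begin{lemma}\label{dir}
Let $w_0$ be a random $C^1$ function on $\overline{Q_M}$ with $|B-w_0|\le1/8$ and $\sup_x\E|\nabla w_0(x)|^4\le C_0$. Let $D(M)$ be the infimum of $J(w_0+\psi)$ over those $\psi\in C_c^\infty(Q_M)$ for which $\phi=B-w_0-\psi$ has mean zero and satisfies $\sup\xi\phi<1$ for $\xi\in\Sigma$. Then $\E D(M)\le\E F(M)+o(M^3)$, where the error depends on $w_0$ only through $C_0$.
\end{lemma}

\section{Main results}\label{MAIN}

We first state the two bounds on the energy, then the estimates on $\gamma$. The proofs are collected in Section \ref{PROOFS}. Let $\gamma_-$ and $\gamma_+$ be the lower and upper limits of $M^{-3}\E F(M)$ as $M\to\infty$. They are finite by Lemma \ref{dual}.

\subsection{Results on the energy}

The upper bound comes with a remainder, which we will need in order to study screening.

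\begin{theorem}\label{upper}
There are a random smooth function $w$ on the torus and a random variable $R\ge\frac1{8\pi}\int|\nabla w|^2$ with the following properties. The function $V-w$ has mean zero and is at most $1$. We have $\E R\le(\gamma_-+o(1))\ell^3$. For every state $s$,
\begin{equation}\label{rem}
H(0)-H(s)\le R-\frac1{8\pi}\int|\nabla(w-w_s)|^2 .
\end{equation}
\end{theorem}

\begin{theorem}\label{lower}
For all $M\ge1$ and $\lambda\in\Lambda$, $\ \liminf\ell^{-3}\E\Gamma\ge M^{-3}\E F_\lambda(M)$.
\end{theorem}

By Lemma \ref{dual}, the last theorem gives $\liminf\ell^{-3}\E\Gamma\ge\gamma_+$. Theorem \ref{upper} gives $\limsup\ell^{-3}\E\Gamma\le\gamma_-$. We conclude as follows.

\begin{corollary}\label{energy}
We have $\gamma_-=\gamma_+=:\gamma$, and $\ell^{-3}\E\Gamma\to\gamma$.
\end{corollary}

\subsection{Results on the constant $\gamma$}

The value $U(0)$ is the energy that close pairs would gain in a constant potential. The random potential always increases it.

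\begin{proposition}\label{gamma}
In all cases $\gamma\ge U(0)+1/(32\pi)$. If $b=0$ and there are two bands, $\gamma\ge7\pi/6$.
\end{proposition}

\subsection{Proofs}\label{PROOFS}

In the next two proofs we fix $M$ and tile the torus by cubes of side $\ell/\lfloor\ell/M\rfloor$. This side tends to $M$. The discrepancy is a dilation with ratio tending to one, which affects none of the limits, and we write $M$ for the side.

\begin{proof}[Proof of Theorem \ref{upper}]
\emph{Step 1: completing the square.} Let $w$ be smooth, and suppose that $\phi=V-w$ has mean zero and that $\xi\phi\le1-\eps$ for $\xi\in\Sigma$. Define
\[
J^\eta(w)=\frac1{8\pi}\int|\nabla w|^2+\eta\sum_{i\text{ active}}\Big(u_i+\sup_{|x-x_i|\le3a}\xi_i\phi(x)-1+\eps\Big)_+ .
\]
Since $w$ has mean zero, $\int w\,d\mu_s=\frac1{4\pi}\int\nabla w\cdot\nabla w_s$. Therefore
\[
A(s)=\int\phi\,d\mu_s+\frac1{8\pi}\int|\nabla w|^2-\frac1{8\pi}\int|\nabla(w-w_s)|^2 .
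\]
Insert this in (\ref{smearup}). Each neutral impurity $i$ contributes $\eta(\xi_i\int\phi\,d\sigma_i-1+\eps)$, which is not positive. For each doublet with a neutral member, we keep one such term and add it to the doublet's binding energy. We discard all the other terms. This proves (\ref{rem}) with $R=J^\eta(w)+Z$. It remains to choose $w$.

\emph{Step 2: cutting into cubes.} Take $w_0$ from Lemma \ref{pot}. For a cube $Q$ of the tiling, consider the functions $\psi\in C_c^\infty(Q)$ whose support is at distance more than $3a$ from $\partial Q$, and for which $\phi=V-w_0-\psi$ has mean zero on $Q$ and satisfies $\xi\phi\le1-\eps$ for $\xi\in\Sigma$. Let $D^\eta(Q)$ be the infimum, over these $\psi$, of the part of $J^\eta(w_0+\psi)$ which comes from the integral over $Q$ and from the carriers in $Q$.

Functions chosen in different cubes do not interfere. Adding near-minimizers to $w_0$, we obtain a function $w$ as in Step 1 with
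\begin{equation}\label{sumD}
J^\eta(w)\le1+\sum_QD^\eta(Q).
\end{equation}

Fix $\chi\in C_c^\infty(Q)$ with values in $[0,1]$ and mean at least $1/2$. Some $\psi=c\chi$ with $|c|\le1/4$ is admissible, and it gives $|\phi|\le3/8$. For this choice, only carriers with $u_i\ge1/2$ contribute, each by at most $\eta u_i$. By Lemmas \ref{pot} and \ref{carr}, $D^\eta(Q)$ is therefore bounded in $L^2$.

\emph{Step 3: the limit in one cube.} Choose a cube which maximizes $\E D^\eta(Q)$ and translate it to $Q_M$. By Lemma \ref{pot}, the pair $(V-V(0),w_0-V(0))$ is tight in $C^0\times C^1$ on a neighborhood of this cube. By Lemma \ref{carr}, the measure
\[
\eta\sum_{\text{carriers}}(1+u_i)\,\delta_{(x_i,\xi_i,z_i)}
\]
converges in probability, vaguely on $\overline{Q_M}\times\{\pm1\}\times[0,\infty)$, to the measure equal to $(1+u(z))\,dx\,dz$ for each sign. Here Point 2 of that lemma rules out an atom at $z=0$. Pass to a subsequence and use Skorokhod's representation, so that all these objects converge almost surely. The limit of the pair is of the form $(B,\tilde w_0)$, and $\tilde w_0$ satisfies the hypotheses of Lemma \ref{dir}.

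Let $\psi$ be admissible for the corresponding $D(M)$, and put $\phi=B-\tilde w_0-\psi$. For suitable numbers $c_\eta\to0$, the function $\psi+c_\eta\chi$ is eventually admissible for $D^\eta$, and the Dirichlet integrals converge. Since $\sup\xi\phi<1$ for $\xi\in\Sigma$, the sum over carriers vanishes if $b>0$, and involves only a bounded range of labels if $b=0$. In the latter case $(u+\xi\phi-1)_+/(1+u)$ extends continuously to $z=0$. In both cases, by (\ref{Urep}), the sum tends to $\int U(\phi)$.

Thus $\limsup D^\eta\le D(M)$ almost surely. The $L^2$ bound of Step 2 lets us take expectations. By Lemma \ref{dir} and (\ref{sumD}),
\[
\limsup\ \ell^{-3}\E J^\eta(w)\le M^{-3}\E F(M)+\delta(M),
\]
where $\delta(M)\to0$ as $M\to\infty$. To finish, let $M$ tend to infinity sufficiently slowly along a sequence which attains $\gamma_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
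\emph{Step 1: fractional states.} Let $P$ be the maximum of the concave function
\[
A(s)+\eta\sum_is_i(u_i-1-2\eps)
\]
over all families $s_i\in[0,1]$ indexed by the active carriers. Round a maximizer to $0$ or $1$ at each site independently, preserving the means. This increases $\cE(\mu_s)$ on average by at most $\eta^2G^a(0)\sum s_i\le\eps\eta\sum s_i$. Hence (\ref{smearlow}) gives
\begin{equation}\label{GP}
\Gamma\ge P-Z .
\end{equation}
In particular $\E P=O(\ell^3)$, by Theorem \ref{upper}.

For a function $w$ write $\phi=V-w$ and $p_i(w)=u_i+\xi_i\int\phi\,d\sigma_i-1-2\eps$. The derivative of our concave function in $s_i$ is $\eta p_i(w_s)$. At a maximizer we therefore have $s_ip_i(w_s)=(p_i(w_s))_+$. Since $A(s)=\frac12\cE(\mu_s)+\int(V-w_s)\,d\mu_s$, this gives
\begin{equation}\label{Pdual}
P=\frac1{8\pi}\int|\nabla w_s|^2+\eta\sum_{i\text{ active}}\big(p_i(w_s)\big)_+ .
\end{equation}
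For a cube $Q$ of the tiling and $w\in H^1(Q)$, put
\[
K(w)=\frac1{8\pi}\int_Q|\nabla w|^2+\eta\sum\big(p_i(w)\big)_+-\lambda\int_Q\phi ,
\]
where the sum is over the active carriers whose balls lie in $Q$. Let $F^\eta(Q)=\inf K$.

\emph{Step 2: coercivity in good cubes.} Let $Q'$ be the cube concentric with $Q$ and of half its side, and let $I=(0,16(|\lambda|+1))$. By Lemma \ref{carr}, both measures $\nu_{Q',\pm1,I}$ converge to the same limit, of mass $2(|\lambda|+1)M^3$. Call $Q$ \emph{good} if each of them has at least half the mass of this limit and at most twice its $H^{-1}$ norm. Distinct cubes are good independently, with a common probability which tends to one. Reversing all signs does not change the set of good cubes.

In this step constants depend on $M$ and $\lambda$. Let $Q$ be good, and let $\hat\nu$ be either of the two measures, normalized to have mass one. Write $\bar\phi$ for the mean of $\phi$ on $Q$. By the $H^{-1}$ bound and Poincar\'e's inequality,
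\[
\Big|\int\phi\,d\hat\nu-\bar\phi\Big|\le\operatorname{osc}_QV+C\|\nabla w\|_{L^2(Q)} .
\]
Since $u_i\ge0$, the carriers of a sign $\xi\in\Sigma$ contribute at least $(|\lambda|+1)M^3(\xi\int\phi\,d\hat\nu-2)_+$ to $K(w)$. Because $\lambda\in\Lambda$, we have
\[
(|\lambda|+1)\sum_{\xi\in\Sigma}(\xi\bar\phi)_+-\lambda\bar\phi\ge c|\bar\phi|
\]
for some $c>0$. It follows that in a good cube
\begin{equation}\label{coer}
K(w)\ge\frac1{16\pi}\int_Q|\nabla w|^2+c|\bar\phi|-C(1+\operatorname{osc}_QV).
\end{equation}

\emph{Step 3: the limit in one cube.} We show that
\begin{equation}\label{liminf}
\liminf\ \E\big[F^\eta(Q)\mathbf 1_{Q\text{ good}}\big]\ge\E F_\lambda(M).
\end{equation}
We may take $Q=Q_M$, and subtract $V(0)$ from both $V$ and $w$. By Skorokhod's representation we may assume that, almost surely, $V\to B$ uniformly, $Q$ is eventually good, and the convergence in Point 1 of Lemma \ref{carr} holds for all dyadic cubes and dyadic intervals.

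Fix such an outcome. Take a subsequence along which $F^\eta(Q)$ tends to its lower limit, which we may suppose finite, and take near-minimizers $w^\eta$. By (\ref{coer}) they are bounded in $H^1(Q)$, so we may assume that they converge weakly to some $w$. Put $\phi=B-w$. The Dirichlet integral is lower semicontinuous, and the term containing $\lambda$ converges.

Consider a dyadic box $Q''\times I''$ with closure in $Q\times(0,\infty)$, and a sign $\xi\in\Sigma$. The corresponding carriers contribute at least
\[
\Big(\int\big(\inf_{I''}u+\xi(V-w^\eta)-1-2\eps\big)\,d\nu_{Q'',\xi,I''}\Big)_+ .
\]
The measures converge strongly in $H^{-1}$ and the $w^\eta$ converge weakly in $H^1$. This expression therefore tends to
\[
\Big(|I''|\int_{Q''}\big(\inf_{I''}u+\xi\phi-1\big)\Big)_+ .
\]
Sum over $\xi\in\Sigma$ and over finitely many disjoint boxes. Then let the boxes become small and exhaust $Q\times(0,\infty)$. By Lebesgue's differentiation theorem, Fatou's lemma and (\ref{Urep}), the lower limit of the whole sum over carriers is at least $\int_QU(\phi)$.

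Hence $\liminf F^\eta(Q)\ge F_\lambda(M)$ almost surely. The lower bound in (\ref{coer}) is uniformly integrable by Lemma \ref{pot}, so Fatou's lemma gives (\ref{liminf}).

\emph{Step 4: summing over cubes.} Let $\cG$ be the union of the good cubes. By (\ref{Pdual}),
\[
P\ge\sum_{Q\text{ good}}F^\eta(Q)+\lambda\int_\cG V-\lambda\int_\cG w_s .
\]
Reversing all signs shows that $\E\int_\cG V=0$. The Cauchy--Schwarz inequality for $\cE$ gives
\[
\Big|\int_\cG w_s\Big|^2\le\cE(\mu_s)\,\cE(\mathbf 1_\cG)\le2P\,\cE(\mathbf 1_\cG).
\]
The expectation of $\mathbf 1_\cG$ is a constant function, and the cubes are good independently. Thus
\[
\E\,\cE(\mathbf 1_\cG)=\sum_Q\operatorname{Var}(\mathbf 1_{Q\text{ good}})\,\cE(\mathbf 1_Q)=o(\ell^3),
\]
because $\cE(\mathbf 1_Q)\le CM^5$. Consequently $\E|\int_\cG w_s|=o(\ell^3)$. The theorem now follows from (\ref{GP}) and (\ref{liminf}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{gamma}]
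Let $w$ be admissible for $F(M)$, with $J(w)\le F(M)+1$, and put $\phi=B-w$.

\emph{The general bound.} By Jensen's inequality, $\int U(\phi)\ge U(0)M^3$. Since $\phi\le1$ and $\phi$ has mean zero, $\int|\phi|\le2M^3$. Let $h$ be a vector of length $8$, so that $\E|B(x+h)-B(x)|=8$. We have
\[
\int_{Q_M\cap(Q_M-h)}|B(x+h)-B(x)|\,dx\le2\int|\phi|+8\int|\nabla w| .
\]
Taking expectations gives $M^{-3}\E\int|\nabla w|\ge\frac12-o(1)$. Hence $M^{-3}\E\int|\nabla w|^2\ge\frac14-o(1)$, which proves the first claim.

\emph{Point charges with two bands.} Here $U(t)\ge\frac\pi6+\frac{k^2}{8\pi}t^2$ with $k=2\pi$. Let
\[
\phi_*(x)=\int\frac{e^{-k|x-y|}}{|x-y|}\,W(dy),\qquad w_*=B-\phi_* .
\]
Then $-\nabla^2w_*=k^2\phi_*$. The field $\phi_*$ is locally H\"older continuous, so $w_*$ is of class $C^2$. The fields $\phi_*$ and $\nabla w_*$ are stationary, and Plancherel's formula gives $k^2\E\phi_*^2=\E|\nabla w_*|^2=2\pi k$. Expanding the squares around $w_*$ and integrating by parts,
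\[
\int_{Q_M}\big(|\nabla w|^2+k^2\phi^2\big)\ge\int_{Q_M}\big(|\nabla w_*|^2+k^2\phi_*^2\big)+2\int_{\partial Q_M}(w-w_*)\,\partial_nw_* .
\]
Since $|w-w_*|\le1+|\phi_*|$, the boundary term has expectation $O(M^2)$. Therefore $\gamma\ge\frac\pi6+\frac{4\pi k}{8\pi}=\frac{7\pi}6$.
\end{proof}

\section{Density of neutral impurities and screening length}\label{APP}

\subsection{States of low energy}

\begin{definition}
A random state $s$, possibly using additional randomness, has \emph{low energy} if $\E[H(s)-\min H]=o(\ell^3)$. In the original units the condition reads $\E[H(s)-\min H]=o(L^3\Delta^{-2})$.
\end{definition}

\begin{theorem}\label{states}
Points 3 and 4 of Theorem \ref{main} hold for every state of low energy.
\end{theorem}

\begin{proof}
\emph{Proof of Point 3.} Fix $\delta\in(-1,1)$, $\delta\ne0$. Let $\Gamma_\delta$ be the energy gained when $\Delta$ is replaced by $(1+\delta)\Delta$, still measured in the present units. By Corollary \ref{energy}, $\ell^{-3}\E\Gamma_\delta\to\gamma(1+\delta)^{-2}$. Using $s$ as a trial state,
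\[
\Gamma_\delta\ge H(0)-H(s)-\delta\eta|s| .
\]
Hence
\[
\delta\,\ell^{-3}\eta\,\E|s|\ge\gamma-\gamma(1+\delta)^{-2}-o(1).
\]
Letting $\delta$ tend to zero from each side gives $\ell^{-3}\eta\,\E|s|\to2\gamma$. Since $\ell^3/\eta=L^3\Delta^{-3}$, this is Point 3.

\emph{Proof of Point 4.} Take $w$ from Theorem \ref{upper} and put $\phi=V-w$. By (\ref{rem}), Corollary \ref{energy} and the low energy of $s$,
\begin{equation}\label{close}
\E\int|\nabla(w-w_s)|^2=o(\ell^3),\qquad\E\int|\nabla w_s|^2\le C\ell^3 .
\end{equation}
Moreover $\int|\phi|\le2\ell^3$, because $\phi\le1$ and $\phi$ has mean zero.

Let $t=r/\Delta^2\ge\eta^{1/3}$ and $f_y(x)=f((x-y)/t)$. Then $r^{-3/2}Y_s=t^{-3/2}\eta Y_s$. Replacing $f_y(x_i)$ by $\int f_y\,d\sigma_i$ changes it by at most $Ca^2/t^2$, and this concerns $O(\eta^{-2}t^3)$ impurities on average. Hence
\[
\eta Y_s(y)=\frac1{4\pi}\int\nabla(V-w_s)\cdot\nabla f_y+\text{error},
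\]
where $\langle|\text{error}|\rangle\le Ca^2t/\eta\le C\eta^{1/3}t$. The same holds for the state $0$, whose potential is $V$. Subtract the two formulas, and use (\ref{close}) together with $\|\nabla f_y\|_1=Ct^2$. We get
\[
\eta\langle|Y_s-Y_0|\rangle\le Ct^2+C\eta^{1/3}t\le Ct^2,
\]
which is the first inequality.

For the second, write $V-w_s=\phi+(w-w_s)$ and integrate by parts in the term containing $\phi$. Since $\|\nabla^2f_y\|_1=Ct$, we get $\eta\langle|Y_s|\rangle\le Ct+o(1)$ for fixed $t$.
\end{proof}

\subsection{Robustness: positive temperature and metastable states}\label{ROB}

Simulations usually produce locally stable states instead of ground states. The second part of the next theorem shows that, when the impurities have positive radius, this has no effect on the asymptotics. We return to the original units, and write $\Gamma(\Delta)$ for $\Gamma$.

\begin{theorem}\label{robust}
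The following states have low energy.
\begin{enumerate}
\item A sample from the measure proportional to $e^{-H/T}$, if $T=o(\Delta/\log\Delta)$.
\item If $b>0$, any state whose energy cannot be lowered by changing a single $s_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Proof of Point 1.} Let $\Psi(T)=T\log\sum_se^{(H(0)-H(s))/T}$. Let $S$ be the entropy of the Gibbs measure at temperature $T$, and let $X$ be the mean of $H(0)-H$ under that measure. Then $\Gamma(\Delta)\le\Psi(T)=X+TS$, while the variational principle gives $\Psi(2T)\ge X+2TS$. Thus
\[
\Gamma(\Delta)-X\le TS\le\Psi(2T)-\Gamma(\Delta).
\]
Put $\tau=8T\log\Delta=o(\Delta)$. Every state satisfies $H(0)-H(s)\le\Gamma(\Delta-\tau)-\tau|s|$. If $N$ is the number of impurities, it follows that
\[
\Psi(2T)\le\Gamma(\Delta-\tau)+2TN\Delta^{-4}.
\]
By Corollary \ref{energy}, $\E[\Gamma(\Delta)-X]=o(L^3\Delta^{-2})$.

\emph{Proof of Point 2.} Let $s$ be such a state, and let $s'$ be any state, with charges $q_i'$. The difference $H(s')-H(s)$ is the sum of the costs of the individual changes, which are non-negative, and of
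\[
\sum_{i<j}(q_i'-q_i)(q_j'-q_j)\,G^b(x_i-x_j).
\]
The kernel $G^b$ is positive semidefinite, and $G^b(0)\le C$. Hence
\begin{equation}\label{meta}
H(s)\le H(s')+C(|s|+|s'|).
\end{equation}
Take $s'=0$, and use $s$ as a trial state for the cost $\Delta/2$. This gives $\Gamma(\Delta/2)\ge(\Delta/2-C)|s|$, so that $\E|s|=O(L^3\Delta^{-3})$. The same bound holds for a ground state. Taking $s'$ to be a ground state in (\ref{meta}) completes the proof.
\end{proof}

Several questions remain open. We do not know the numerical value of $\gamma$ in any of the four cases. We have not treated the geometry of the puddles, or the percolation level of the potential which governs conduction in \cite{SCS}. For point charges and one band, the Euler--Lagrange equation of the limit problem is formally
\[
-\nabla^2\phi=4\pi\Big(W+\lambda-\frac{\pi}{6(1-\phi)^3}\Big),
\]
with a possible reflection term on $\{\phi=1\}$. The same singular drift appears in Zambotti's equations for Bessel bridges \cite{Z}. It would be interesting to know whether the reflection term vanishes, since it represents the electrons which are not bound to close pairs.

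\section{Appendix}

\begin{proof}[Proof of Lemma \ref{smear}]
Let $H^a$ be the energy computed with the kernel $G^a$. Expanding the quadratic form gives
\[
H^a(0)-H^a(s)=A(s)-\eta|s|-\tfrac12\eta^2G^a(0)|s|,
\]
and $0\le\eta G^a(0)\le C\eta/a\le C\eta^{1/10}$. If $b>0$ then $H=H^a$, and the lemma holds with $Z=0$.

Let $b=0$. By Newton's theorem, smearing two unit charges in $\R^3$ lowers their interaction by an amount $g(x)$ which vanishes for $|x|\ge2a$ and satisfies
\[
\max\Big(0,\frac1{|x|}-\frac Ca\Big)\le g(x)\le\frac1{|x|}.
\]
Its mean on the torus is $\bar g\le Ca^2\ell^{-3}$. We have $G-G^a=g-\bar g$, since both sides have the same Laplacian and mean zero. Therefore $H(0)-H(s)$ exceeds $H^a(0)-H^a(s)$ by
\[
\eta^2\sum_{i<j}\xi_i\xi_j\max(s_i,s_j)\big(g(x_i-x_j)-\bar g\big).
\]

Let $N$ be the number of impurities. The terms containing $\bar g$ total at most $\eta^2\bar gN|s|$ in absolute value. If $N\le2\E N$, this is at most $Ca^2|s|\le C\eta^{11/10}|s|$. Otherwise it is at most $Z_1=N^2\mathbf 1_{N>2\E N}$, and $\E Z_1\to0$.

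Let $Z_2$ be the sum of $\eta^2/|x_i-x_j|$ over those pairs of neighbors in which some member has a further neighbor. By Mecke's formula,
\[
\E Z_2\le C\ell^3\,\eta^2\,\eta^{-6}\,a^2a^3=C\ell^3\eta^{1/2}.
\]
The remaining pairs of neighbors are isolated. Those of opposite signs make a non-positive contribution, which is zero if $s$ is supported on carriers. A doublet with a neutral member contributes between $\eta(u_i-C\eta/a)$ and $\eta u_i$. Both inequalities follow, with $\eps=C\eta^{1/10}$ and $Z=Z_1+Z_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pot}]
Write $V(x)-V(y)=\eta\sum\xi_ik(x_i)$, and let $h=|x-y|\le10$. The potential of a smeared unit charge is at most $C/(a+d)$ in absolute value at distance $d$, and its gradient is at most $C/(a+d)^2$. Use the first bound within distance $2h$ of $x$ and the second elsewhere. This gives $\|k\|_2^2\le Ch$. Since $\eta\le a^{10/9}$, we also have
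\[
\eta\|k\|_\infty\le C\frac\eta a\min\Big(1,\frac ha\Big)\le Ch^{1/9}.
\]
By (\ref{mom}), $\E|V(x)-V(y)|^p\le C_ph^{p/9}$ for even $p$. By Kolmogorov's criterion, the H\"older seminorm of $V$ of order $1/10$ on a ball of radius $2$ has bounded moments of all orders. This gives tightness and the moment bounds.

For any linear combination of increments, the cumulants of order greater than two tend to zero, because $\eta/a\to0$. The variance tends to that of $B$ by dominated convergence. This proves convergence in law.

Take a smooth partition of unity $(\chi_j)$, subordinate to unit balls, with bounded overlap and bounded derivatives. Let $K_j$ be one plus the H\"older seminorm of $V$ on the doubled $j$th ball. Let $V_j$ be $V$ mollified at radius $r_j=(8K_j)^{-10}$. On the $j$th ball, $|V-V_j|\le1/8$, and the first and second derivatives of $V_j$ are at most $Cr_j^{-2}$. The function $w_0=\sum\chi_jV_j$ has the required properties: the derivatives of the $\chi_j$ sum to zero, so only differences of the $V_j$, and not their values, enter the derivatives of $w_0$. The same construction applies to $B$.
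\end{proof}

\begin{proof}[Proof of Lemma \ref{carr}]
The carriers of a given sign form a point process in the variables $(x,z)$. We claim that its intensity is at most $\eta^{-1}dx\,dz$, with asymptotic equality on bounded sets, and that its second factorial moment measure is at most $(\eta^{-1}dx\,dz)^{\otimes2}$.

For $b>0$ the process is Poisson and the claim is clear. For $b=0$, if we ignore the isolation condition, Mecke's formula gives the intensity
\[
\tfrac12\big(\tfrac12\eta^{-2}\big)^2\,4\pi\rho^2\,d\rho\,dx=\eta^{-1}dz\,dx,
\]
where $\rho$ is the distance between the two members. The isolation condition fails with conditional probability $O(\eta^{-2}a^3)=o(1)$. Distinct carriers belong to disjoint doublets, so Mecke's formula for four points gives the bound on the second moment measure.

By Chebyshev's inequality, $\eta$ times the number of carriers in any bounded box converges in probability to the volume of that box. This gives weak convergence. Point 2 also follows, since $u$ and $u^2$ are integrable near $z=0$.

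For convergence in $H^{-1}$ it suffices to show that the Coulomb energy in $\R^3$ of the difference of the two measures tends to zero. Split the kernel as $\min(1/|x|,1/\rho)+k_\rho(x)$, where $k_\rho\ge0$ and $\int k_\rho\le C\rho^2$. The first part contributes $o(1)$, by weak convergence. In the second part we may drop the cross term, which is negative. The moment bounds show that what remains has expectation at most $C\eta/a+C\rho^2$, the first term coming from the self-energies. Now let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dual}]
\emph{Step 1: a random multiplier.} Let $v(m)$ be the infimum of $M^{-3}J(w)$ over those $w$ for which $B-w$ has mean $m$. This function is convex and non-negative. It is infinite for $m>1$, and, with two bands, for $m<-1$. With one band it is non-decreasing.

Take $w_0$ for $B$ from Lemma \ref{pot} and shift it by constants. This shows that $v\le X$ on $[-\frac12,\frac12]$, where $X=C+M^{-3}\int_{Q_M}|\nabla w_0|^2$ and $\E X^2\le C$. In particular $\E F(M)\le CM^3$.

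Put $\theta(\lambda)=M^{-3}F_\lambda(M)=\inf_m(v(m)-\lambda m)$. Let $\lambda_*$ be a subgradient of $v$ at $0$. Then $|\lambda_*|\le2X$ and $\theta(\lambda_*)=M^{-3}F(M)$, and $\lambda_*\ge0$ in the case of one band. The restrictions on $m$ give
\[
-|\lambda|\le\theta(\lambda)\le X\quad(\lambda\in\Lambda),\qquad\theta(\lambda)\le\theta(\lambda+\delta)+\delta\quad(\delta>0).
\]

\emph{Step 2: concentration.} Fix $\lambda\in\Lambda$ and let $\Theta=(F_\lambda(M)+|\lambda|M^3)^{1/2}$. Then $\Theta$ is the infimum over $w$ of
\[
\Big(\frac1{8\pi}\int_{Q_M}|\nabla w|^2+\Pi(B-w)\Big)^{1/2}
\]
for a non-negative functional $\Pi$. Adding $h\in L^2(\R^3)$ to $W$ adds to $B$ a function $B_h$ with $|\nabla B_h|\le|x|^{-2}*|h|$. By the inequalities of H\"older and of Hardy--Littlewood--Sobolev,
\[
\|\nabla B_h\|_{L^2(Q_M)}\le M\|\nabla B_h\|_6\le CM\|h\|_2 .
\]
Replacing $w$ by $w+B_h$ shows that $\Theta$ changes by at most $CM\|h\|_2$. Thus $\operatorname{Var}\Theta\le CM^2$. Since $\E\Theta^2\le C_\lambda M^3$, we obtain
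\[
\E|\theta(\lambda)-\E\theta(\lambda)|\le C_\lambda M^{-1/2}.
\]

\emph{Step 3: a finite grid.} Fix $K\ge1$ and $\delta\in(0,1)$, and let $\Lambda'$ be the set of points of $\Lambda\cap\delta\mathbf Z$ of modulus at most $K+1$. If $2X\le K$, some point of $\Lambda'$ lies in $(\lambda_*,\lambda_*+\delta]$. By Step 1,
\[
M^{-3}F(M)\le\delta+\max_{\Lambda'}\theta+(X+K+1)\mathbf 1_{2X>K}.
\]
The last term has expectation at most $C/K$. By Step 2, $\E\max_{\Lambda'}\theta\le\sup_\Lambda\E\theta+o(1)$. Let $M\to\infty$, and then $\delta\to0$ and $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dir}]
Fix $K\ge2$ and $\delta\in(0,\frac12)$. Let $w$ be admissible for $F(M)$ with $J(w)\le F(M)+1$. Put $\phi=B-w$, $\phi_0=B-w_0$ and $\psi=w-w_0=\phi_0-\phi$. Then $\psi\ge-2$ and $\int|\psi|\le3M^3$. With two bands we also have $\psi\le2$.

\emph{Step 1: truncation and cutoff.} Choose $\chi\in C_c^\infty(Q_M)$ with values in $[0,1]$, equal to $1$ at distance more than $\sqrt M$ from the boundary, and with $|\nabla\chi|\le C/\sqrt M$. Let $\psi_1=\chi\min(\psi,K)$ and $\phi_1=\phi_0-\psi_1$. The set $S=\{\psi>K\}\cup\{\chi<1\}$ has volume at most $CM^3(K^{-1}+M^{-1/2})$.

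Outside $S$ we have $\phi_1=\phi$, and on $S$ the value $\phi_1$ lies between $\phi$ and $\phi_0$. Hence $\xi\phi_1\le1$ for $\xi\in\Sigma$, and $U(\phi_1)\le U(\phi)+C\mathbf 1_S$. The mean of $\phi_1$ lies between $-CK/\sqrt M$ and $1$. With two bands it is also at most $CK/\sqrt M$.

\emph{Step 2: restoring the mean.} Put $\psi_2=(1-\delta)\psi_1+c\chi$, where $c$ is chosen so that
\[
\phi_2=\phi_0-\psi_2=(1-\delta)\phi_1+\delta\,(\phi_0-c\chi/\delta)
\]
has mean zero. For large $M$ we have $-\delta/4\le c\le2$, and $c\le\delta/4$ with two bands. Thus $\xi(\phi_0-c\chi/\delta)\le\frac12$ for $\xi\in\Sigma$. It follows that $\xi\phi_2\le1-\delta/2$ and, by convexity, that $U(\phi_2)\le U(\phi_1)+C\delta$.

With $\alpha=(1-\delta)\chi\mathbf 1_{\psi\le K}$, we have $1-\alpha\le\delta+\mathbf 1_S$ and
\[
\nabla(w_0+\psi_2)=\alpha\nabla w+(1-\alpha)\nabla w_0+O(K/\sqrt M).
\]
Altogether,
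\[
J(w_0+\psi_2)\le(1+\delta)J(w)+C\int(\delta+\mathbf 1_S)(1+|\nabla w_0|^2)+CK^2M^2/\delta .
\]
By the Cauchy--Schwarz inequality and Lemma \ref{dual}, the right side has expectation at most $\E F(M)+C(\delta+K^{-1/2}+o(1))M^3$.

\emph{Step 3: smoothing.} Mollifying $\psi_2$ at a small radius preserves its integral and keeps its support inside $Q_M$. Since $\phi_0$ is uniformly continuous, the resulting field $\phi_3$ satisfies $\xi\phi_3\le1-\delta/3$ for $\xi\in\Sigma$ once the radius is small enough. On that range $U$ is Lipschitz, so the energies converge as the radius tends to zero. Hence $D(M)\le J(w_0+\psi_2)$. Since $\delta$ and $K$ are arbitrary, the lemma follows.
\end{proof}

\end{document}
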